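\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=2.5cm]{geometry}
\usepackage[hidelinks]{hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\ALG}{\mathsf{ALG}}
\newcommand{\OPT}{\mathsf{OPT}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\ket}[1]{|#1\rangle}
\newcommand{\bs}[1]{\boldsymbol{#1}}

\title{Near-Linear Depth Barriers for Quantum and Quantum-Inspired
Approximate Optimization Algorithms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove depth lower bounds for the Quantum Approximate Optimization Algorithm
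(QAOA) and its mean-field analogue (MF-AOA) on the Gaussian $q$-spin glass with
$N$ spins. For every $q$, the MF-AOA needs $\Omega(N)$ layers to exceed the
algorithmic threshold $\ALG$ by any fixed amount, whatever its schedule,
catalyst and rounding rule. The same holds for every Approximate Message Passing
(AMP) algorithm. No overlap gap conjecture or Lipschitz condition is assumed.
For every large fixed $q$, the QAOA with up to $cN/\log N$ layers has
approximation ratio $O((\log q/q)^{1/4})$, even when its polynomially bounded
angles are optimized for the instance. Earlier obstructions for either algorithm
on this model reached at most logarithmic depth. Both results are query lower
bounds, so they allow unlimited computation between layers.
\end{abstract}

\section{Introduction}
In many random optimization problems, two good solutions are either close
together or far apart. This is the Overlap Gap Property (OGP), and it obstructs
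algorithms whose output responds stably to a change of the instance. The
available stability estimates for an iterative algorithm deteriorate
exponentially with the number $p$ of iterations. Arguments of this kind therefore
stop when $p$ is logarithmic in the problem size $N$.

Goh and M\"uller \cite{GM} recently used the OGP to compare the Quantum
Approximate Optimization Algorithm (QAOA) \cite{QAOA} with the Mean-Field
Approximate Optimization Algorithm (MF-AOA) \cite{MFAOA}. They write the MF-AOA
as an Approximate Message Passing (AMP) algorithm and conclude from
Ref.~\cite{GJ} that it stays away from the optimum of the $q$-spin glass. Their
theorem requires fixed depth, even $q\ge4$, truncated fields, and a conjectured
OGP on the solid cube. For the QAOA they give numerical evidence that the barrier
is crossed only at large depth, and they point to the lack of analytic tools
beyond logarithmic depth.

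In this paper, we prove barriers for both algorithms at linear or nearly linear
depth. For the MF-AOA (Sec.~\ref{sec:mf}) we remove all four requirements. Up to
depth $cN$, its energy density is at most $\ALG+\epsilon$, where $\ALG$ is the
threshold of El Alaoui, Montanari and Sellke \cite{AMS}. This threshold is
strictly below the optimum for all $q\ge3$. For the QAOA (Sec.~\ref{sec:qaoa}) we
show that, for any $\epsilon>0$ and all large enough $q$, depth $cN/\log N$ does
not suffice to reach energy density $\epsilon$. The optimum, in contrast, is close
to $\sqrt{2\log2}$. In place of stability, both proofs use the fact that $p$
layers probe the couplings along a subspace of dimension at most $p$, or along a
superposition of such subspaces.

\subsection{Notation}
Let $\mathcal B^N=\{-1,1\}^N$ and $\mathcal H^N=[-1,1]^N$. We write $|\cdot|$ for
Euclidean and Frobenius norms, $\hat x=x/\sqrt N$ for $x\in\R^N$, and $P_V$ for
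the orthogonal projection onto $V$. Logarithms are natural. Fix $q\ge2$ and let
$J\in(\R^N)^{\otimes q}$ have independent standard Gaussian entries. The $q$-spin
glass is
\begin{align}
H(x)=\sqrt N\,J(\hat x),\qquad J(y)=\ip{J}{y^{\otimes q}} .
\end{align}
Thus $H(x)\sim\mathcal N(0,N)$ for $x\in\mathcal B^N$. We set $\xi(t)=t^q$.
Asymptotic notation in $N$ holds with all other parameters fixed.

\subsection{Related Works}
Ref.~\cite{AMS} introduced $\ALG$ and showed by stochastic control that it bounds
a class of incremental AMP algorithms at fixed depth. Huang and Sellke \cite{HS}
proved for even models that it bounds all algorithms with a dimension-free
Lipschitz constant, so an unconditional barrier at fixed depth is already known.
Their method was extended to further Hamiltonians in Ref.~\cite{HSS}, and OGP
obstructions were extended to polynomials of degree $o(N)$ in Ref.~\cite{HS2}. The
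Lipschitz constant and the degree of an iteration can grow exponentially in $p$,
so these results do not reach polynomial depth. Query lower bounds are known for
the continuous random energy model \cite{ABM} and for eigenvector problems
\cite{SER}. Our classical proof combines Bolthausen's Gaussian conditioning
\cite{Bolt} with the control interpretation of the Parisi equation \cite{AC,AMS}.
The new step is to fix the $p+1$ coordinates of the output in the basis generated
by the queries. This produces martingales whose tails survive a union bound.

The QAOA is obstructed up to logarithmic depth on sparse instances
\cite{FGG,CLSS}. On the dense model with even $q\ge4$, obstructions were proved at
constant depth \cite{BGMZ} and at depth $o(\log\log N)$ \cite{AM}, and
Ref.~\cite{Goh} argues for logarithmic depth. The recent spin--boson analyses
\cite{BKS,KBLS} keep the depth fixed as $N$ grows. For $q=2$, constant depth
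approaches the optimum \cite{OAI}, so a barrier must restrict $q$. Our quantum
proof follows Zhandry \cite{Zh} in treating the random input as a quantum
register, and it uses a hybrid argument in the spirit of Ref.~\cite{BBBV}. The
measurement that we apply to this register is of the covariant type used in state
tomography \cite{Keyl,HHJWY}.

\section{Background}
\subsection{QAOA}
Let $\hat C\ket z=H(z)\ket z$ for $z\in\mathcal B^N$, and let
$\hat B=\sum_j\hat X_j$. At depth $p$ the QAOA measures
\begin{align}
\ket{\bs\gamma,\bs\beta}=e^{-i\beta_p\hat B}e^{-i\gamma_p\hat C}\cdots
e^{-i\beta_1\hat B}e^{-i\gamma_1\hat C}\ket+^{\otimes N}
\end{align}
in the computational basis. By periodicity we may take $\beta_t\in[0,2\pi]$.

\subsection{AMP and MF-AOA}
An AMP iteration forms a vector $x$ from the previous iterates, contracts the
coupling tensor with $x$ in all slots but one, and computes the next iterate from
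the result. The MF-AOA keeps $N$ unit vectors $\bs n_i\in\R^3$, initially along
the $x$ axis. A layer rotates $\bs n_i$ about the $z$ axis by an angle
proportional to $\partial_iH(n_1^z,\dots,n_N^z)$ plus a random catalyst field, and
then rotates all spins about the $x$ axis. The usual output is
$(\operatorname{sign}n_i^z)_{i\le N}$. We place no condition on the angles, the
catalyst or the rounding rule, except that they access $J$ only through the
computed fields.

\subsection{The Algorithmic Threshold}\label{sec:alg}
For a step function $\zeta:[0,1)\to[0,\infty)$, let $\Phi=\Phi_\zeta$ solve
\begin{align}\label{eq:pde}
\partial_t\Phi+\tfrac12\xi''(t)\big(\partial_x^2\Phi+\zeta(t)(\partial_x\Phi)^2\big)=0,
\qquad\Phi(1,x)=|x| .
\end{align}
The solution is explicit by the Cole--Hopf transformation. It is even, convex and
$1$-Lipschitz in $x$, and smooth in $x$ for $t<1$. Define
\begin{align}
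\mathsf P(\zeta)=\Phi_\zeta(0,0)-\frac12\int_0^1t\,\xi''(t)\zeta(t)\,dt,
\qquad\ALG=\inf_\zeta\mathsf P(\zeta).
\end{align}
We quote three facts.
\begin{enumerate}
\item The functional $\mathsf P$ extends, continuously in $L^1(\xi''dt)$, to the
class $\mathcal L$ of $\zeta\ge0$ for which $\xi''\zeta$ is integrable and has
bounded variation on each $[0,t]$ with $t<1$. Hence
$\ALG=\inf_{\mathcal L}\mathsf P$. For $\zeta\in\mathcal L$, the derivative
$\partial_x^2\Phi_\zeta$ is bounded on $[0,\frac12]\times\R$ \cite{AMS}.
\item If the infimum over $\mathcal L$ is attained, then for each $\epsilon>0$ a
bounded number of AMP iterations finds a point of $\mathcal H^N$ with
$H/N\ge\ALG-\epsilon$ with high probability \cite{AMS}.
\item The optimum $\max_{\mathcal B^N}H/N$ converges to a constant $\OPT$. It
equals the minimum of $\mathsf P$ over nondecreasing integrable $\zeta$, and this
minimum is attained \cite{AC}. As $q\to\infty$, $\OPT\to\sqrt{2\log2}$ \cite{GJK}.
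\end{enumerate}
For completeness, Appendix~\ref{app:gap} checks that $\ALG<\OPT$ for all $q\ge3$.

\section{MF-AOA Within the Field-Query Framework}\label{sec:mf}
\begin{dfn}
A \emph{field query} at $x\in\R^N$ returns the $q$ vectors obtained by contracting
$J$ with $x$ in all slots but one. A \emph{field algorithm of depth $p$} makes
queries $x^1,\dots,x^p$ and outputs $z\in\mathcal H^N$. Each query, and the output,
is an arbitrary measurable function of the earlier answers and of a random seed
independent of $J$.
\end{dfn}
A field query determines $\nabla H(x)$. Hence $p$ layers of the MF-AOA, or $p$
iterations of AMP, form a field algorithm of depth $p$. This includes the final
rounding.

\begin{thm}\label{thm:mf}
For every $q\ge2$ and $\epsilon>0$ there is $c>0$ such that, for large $N$, every
field algorithm of depth $p\le cN$ satisfies
\begin{align}
\Prob\big(H(z)\ge(\ALG+\epsilon)N\big)\le e^{-cN}.
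\end{align}
\end{thm}
By a union bound, the barrier persists if one runs the MF-AOA with $e^{cN/2}$
schedules and catalysts and keeps the best result. By the second fact of
Sec.~\ref{sec:alg}, the level $\ALG$ cannot be lowered for field algorithms
whenever its infimum is attained. The rest of this section proves the theorem.

\paragraph{Revealing the couplings.}
Let $n=p+1$. Apply Gram--Schmidt to $x^1,\dots,x^p,z$ to obtain orthonormal vectors
$v_1,\dots,v_n$. When a vector lies in the span of its predecessors, choose a new
orthogonal direction by a fixed measurable rule. Put
$V_t=\operatorname{span}(v_1,\dots,v_t)$. Let $\mathcal T_t$ be the span of the
product tensors with at least $q-1$ factors in $V_t$, so that
$\mathcal T_0=\{0\}$. The first $t$ answers are determined by the queries and
$P_{\mathcal T_t}J$.

Let $g_1,\dots,g_n$ be auxiliary independent standard Gaussian vectors in $\R^N$.
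Let $\mathcal F_t$ be generated by the seed and by $P_{\mathcal T_s}J$ and $g_s$
for $s\le t$. Then $v_t$ and $\mathcal T_t$ are $\mathcal F_{t-1}$-measurable.
Orthogonal components of a standard Gaussian are independent, so induction on $t$
gives
\begin{align}\label{eq:fresh}
\text{given $\mathcal F_t$, the tensor $P_{\mathcal T_t^\perp}J$ is standard
Gaussian on $\mathcal T_t^\perp$.}
\end{align}
Note that a product tensor with two factors orthogonal to $V_t$ lies in
$\mathcal T_t^\perp$.

\paragraph{Linearizing the energy.}
Fix a deterministic $a\in\R^n$ with $|a|\le1$, and set
\begin{align}
y_t=\sum_{s\le t}a_sv_s,\qquad r_t=|y_t|^2=\sum_{s\le t}a_s^2,\qquad
b_t^2=\xi'(r_t)-\xi'(r_{t-1}).
\end{align}
The numbers $r_t$ and $b_t$ are deterministic, and $y_t$ is
$\mathcal F_{t-1}$-measurable. Define the $\mathcal F_t$-measurable quantities
\begin{align}
D_t&=P_{V_t^\perp}\big(\nabla J(y_t)-\nabla J(y_{t-1})\big),\\
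e_t&=J(y_t)-J(y_{t-1})-a_t\ip{\nabla J(y_{t-1})}{v_t}.
\end{align}
For $w\perp V_t$, the number $\ip{D_t}w$ pairs $J$ with the sum of the $q$
insertions of $w$ into $y_t^{\otimes(q-1)}-y_{t-1}^{\otimes(q-1)}$. These
insertions are mutually orthogonal, and their squared norms add up to $b_t^2|w|^2$.
On expanding $y_t=y_{t-1}+a_tv_t$, every term contains both $w$ and $v_t$, so it
lies in $\mathcal T_{t-1}^\perp$. By Eq.~\eqref{eq:fresh}, the vector
\begin{align}
W_t=D_t+b_tP_{V_t}g_t
\end{align}
has law $\mathcal N(0,b_t^2I_N)$ given $\mathcal F_{t-1}$. Similarly, $e_t$ pairs
$J$ with the terms of $y_t^{\otimes q}$ that contain $v_t$ at least twice. Given
$\mathcal F_{t-1}$, it is a centered Gaussian of variance at most
$r_t^q-r_{t-1}^q$.

Since $\nabla J(0)=0$, we have
$\ip{\nabla J(y_{t-1})}{v_t}=\sum_{s<t}\ip{D_s}{v_t}$. Summing over $t$ and using
$D_s\perp V_s$ gives $J(y_n)=\sum_te_t+\sum_s\ip{D_s}{y_n}$. That is,
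\begin{align}\label{eq:linear}
J(y_n)=\ip Y{y_n}+Z,\qquad Y=\sum_tW_t,\qquad
Z=\sum_t\big(e_t-b_t\ip{g_t}{y_t}\big).
\end{align}
Here $Y\sim\mathcal N(0,\xi'(r_n)I_N)$. The summands of $Z$ are conditionally
centered Gaussians whose variances add up to at most $1+q$. Hence
\begin{align}\label{eq:tails}
\Prob\big(Z>\epsilon\sqrt N/4\big)\le e^{-\epsilon^2N/(32(q+1))},\qquad
\Prob\big(|Y|>2\sqrt{qN}\big)\le e^{-N/2}.
\end{align}

\paragraph{A supermartingale.}
Choose a step function $\zeta$ with $\mathsf P(\zeta)\le\ALG+\epsilon/4$, and write
$\nu(r,r')=\int_r^{r'}\xi''\zeta$. For $0\le r\le r'\le1$, real $x$ and $u$, and a
standard Gaussian $g$,
\begin{align}\label{eq:step}
\E\,\Phi\Big(r',\,x+u\,\nu(r,r')+\sqrt{\xi'(r')-\xi'(r)}\,g\Big)
\le\Phi(r,x)+\tfrac12u^2\nu(r,r').
\end{align}
Indeed, the two sides agree at $r'=r$. By Eq.~\eqref{eq:pde}, the derivative of the
left side in $r'$ is
$\xi''\zeta\,\E[u\,\partial_x\Phi-\frac12(\partial_x\Phi)^2]\le\frac12\xi''\zeta u^2$.
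Taking $r'=1$ and $u=\pm1$ with $ux=|x|$, Jensen's inequality also gives
\begin{align}\label{eq:terminal}
\Phi(r,x)\ge|x|+\tfrac12\nu(r,1).
\end{align}
Put $\nu_t=\nu(r_{t-1},r_t)$ and define
\begin{align}
X_t=\sum_{s\le t}\big(W_s+\nu_s\sqrt N\,y_s\big),\qquad
S_t=\sum_{i=1}^N\Phi(r_t,X_{t,i})-\frac N2\sum_{s\le t}\nu_sr_s .
\end{align}
Apply Eq.~\eqref{eq:step} in coordinate $i$ with $u=\sqrt N\,y_{t,i}$, which is
$\mathcal F_{t-1}$-measurable. Summing over $i$ gives
$\E[S_t\mid\mathcal F_{t-1}]\le S_{t-1}$. Given $\mathcal F_{t-1}$, the variable
$S_t$ is a $\sqrt N$-Lipschitz function of $W_t$. Gaussian concentration yields
$\E[e^{\theta(S_t-S_{t-1})}\mid\mathcal F_{t-1}]\le e^{\theta^2Nb_t^2/2}$ for
$\theta\ge0$. Since $\sum_tb_t^2\le q$,
\begin{align}\label{eq:super}
\Prob\big(S_n>N\Phi(0,0)+\epsilon N/4\big)\le e^{-\epsilon^2N/(32q)} .
\end{align}
None of these tail bounds depends on the depth.

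\paragraph{Union bound.}
By the standard net bound on the injective norm of a Gaussian tensor, there is
$L=L(q)$ such that $J(\cdot)$ is $L\sqrt N$-Lipschitz on the unit ball with
probability at least $1-e^{-N}$. Choose $\rho\in(0,1)$ with
$\rho\,(\nu(0,1)+2\sqrt q+L)<\epsilon/4$. The unit ball of $\R^n$ has a $\rho$-net
of size at most $(3/\rho)^n$. If $c$ is small and $p\le cN$, then with probability
at least $1-e^{-cN}$ the Lipschitz bound holds and none of the events in
Eqs.~\eqref{eq:tails} and \eqref{eq:super} occurs for any $a$ in the net.

Work on this event. Since $\hat z\in V_n$ and $|\hat z|\le1$, some $a$ in the net
has $|\hat z-y_n|\le\rho$. For this $a$ we have $\ip{y_t}{\hat z}\ge r_t-\rho$ for
all $t$. Eq.~\eqref{eq:terminal} and $|z_i|\le1$ give
\begin{align}
S_n&\ge\ip{X_n}z+\frac N2\nu(r_n,1)-\frac N2\sum_t\nu_tr_t\notag\\
&\ge\ip Yz+\frac N2\Big(\sum_t\nu_tr_t+\nu(r_n,1)\Big)-N\rho\,\nu(0,1)\notag\\
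&\ge\ip Yz+\frac N2\int_0^1t\,\xi''(t)\zeta(t)\,dt-N\rho\,\nu(0,1).
\end{align}
Therefore $\ip Yz/N\le\mathsf P(\zeta)+\epsilon/4+\rho\,\nu(0,1)$. By
Eq.~\eqref{eq:linear},
\begin{align}
\frac{H(z)}N\le\frac{J(y_n)}{\sqrt N}+L\rho
\le\frac{\ip Yz}N+2\sqrt q\,\rho+\frac\epsilon4+L\rho<\ALG+\epsilon .
\end{align}
This proves Theorem~\ref{thm:mf}. \qed

\section{Query Analysis of QAOA}\label{sec:qaoa}
A quantum algorithm has no history of queries on which to condition, so the QAOA
needs a different argument. We again work in a larger class.

\begin{dfn}
A \emph{phase algorithm of depth $p$} acts on a finite-dimensional Hilbert space
$\mathcal K$. Each vector $\ket b$ of an orthonormal basis carries a point
$x^b\in\mathcal H^N$, and $\hat C\ket b=H(x^b)\ket b$. The algorithm prepares
\[
U_pe^{-i\gamma_p\hat C}\cdots U_1e^{-i\gamma_1\hat C}\psi_0
\]
and obtains $z\in\mathcal B^N$ from a projective measurement
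$(\Pi_x)_{x\in\mathcal B^N}$. The unit vector $\psi_0$, the unitaries $U_t$, the
angles $\gamma_t$, the points $x^b$ and the measurement do not depend on $J$.
\end{dfn}

Fix $\epsilon\in(0,1]$, and let $\delta\in(0,\frac12)$ solve
$-\delta\log\delta-(1-\delta)\log(1-\delta)=\epsilon^2/16$. We assume
\begin{align}\label{eq:q}
\lfloor q/2\rfloor\ge\frac{134}{\delta\epsilon^2}.
\end{align}
This holds once $q\ge C\epsilon^{-4}\log(2/\epsilon)$, for an absolute constant $C$.

\begin{thm}\label{thm:qaoa}
Assume Eq.~\eqref{eq:q} and fix a positive integer $A$. There is $c>0$ such that,
for large $N$, every phase algorithm with $p\le cN/\log N$ and $|\gamma_t|\le N^A$
satisfies
\begin{align}
\Prob\big(H(z)\ge\epsilon N\big)\le e^{-\epsilon^2N/10}.
\end{align}
The probability is over both $J$ and the measurement.
\end{thm}

\begin{cor}\label{cor:qaoa}
Under the same assumptions, and with a smaller $c$, the following holds with
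probability $1-e^{-\Omega(N)}$ over $J$. For all $p\le cN/\log N$ and all angles
with $|\gamma_t|\le N^A$, measuring $\ket{\bs\gamma,\bs\beta}$ gives
$H(z)\ge\epsilon N$ with probability at most $e^{-\epsilon^2N/20}$, and
$\langle\bs\gamma,\bs\beta|\hat C\ket{\bs\gamma,\bs\beta}\le\epsilon N+1$.
\end{cor}
Taking $\epsilon$ of order $(\log q/q)^{1/4}$ and using $\OPT\to\sqrt{2\log2}$
gives the approximation ratio stated in the abstract.

The proof has three parts. For each string $x$, we approximate the state by one
that barely depends on certain couplings aligned with $x$. The squared errors,
summed over all $2^N$ strings, total only $O(e^{\epsilon^2N/8})$. In each
approximating state, the event $H(x)\ge\epsilon N$ costs a factor
$e^{-\epsilon^2N/4}$. A telescoping sum over time then multiplies these two
estimates.

Throughout, $1\le p\le cN/\log N$, and we set
\begin{align}
n_0=N^{q+2A+4},\qquad m=\big\lceil N/\sqrt{\log N}\,\big\rceil,\qquad
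K=e^{\epsilon^2N/8}.
\end{align}
A quantity is \emph{negligible} if it is $e^{-\omega(N)}$, uniformly over the
algorithm. Thus $m=o(N)$ while $N^{-m}$ is negligible. A negligible quantity stays
negligible after multiplication by $e^{O(N)}$.

\subsection{Low-Rank Structure of the State}\label{sec:rank}
We regard a state as a function $\psi(J)\in\mathcal K$, with norm
$\|\psi\|^2=\E|\psi(J)|^2$. It is an element of $\mathcal K\otimes\mathfrak F$,
where $\mathfrak F$ is the complex Gaussian $L^2$ space. The Hermite expansion
identifies the degree-$n$ part of $\mathfrak F$ with
\begin{align}
\operatorname{Sym}^n\big((\C^N)^{\otimes q}\big)\subset(\C^N)^{\otimes\ell},
\qquad\ell=qn .
\end{align}
The degree-$n$ part of $e^{i\ip JT}$ is a multiple of $T^{\otimes n}$.

We use standard facts on representations of the unitary group \cite{FH}. By
Schur--Weyl duality,
$(\C^N)^{\otimes\ell}=\bigoplus_\lambda\mathbb S_\lambda(\C^N)\otimes[\lambda]$,
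where $\lambda$ runs over partitions of $\ell$. Write
$d_N(\lambda)=\dim\mathbb S_\lambda(\C^N)$. If $\dim V\le p$, then
$V^{\otimes\ell}$ lies in the sum of the terms in which $\lambda$ has at most $p$
rows. Let $\mathfrak F_p\subset\mathfrak F$ consist of the functions whose Hermite
components all lie in that sum.

Cut each $e^{-i\gamma_t\hat C}$ into pieces of angle at most $1/(N^2n_0)$. The
algorithm becomes
\begin{align}
\psi_r=Q_r\psi_{r-1},\qquad Q_r=U'_re^{-i\tau_r\hat C},\qquad
|\tau_r|\le\frac1{N^2n_0},\qquad 1\le r\le M,
\end{align}
where $M=N^{O(1)}$, and $U'_r$ is the identity except at the end of a layer. The
pieces of one layer are diagonal in the same basis. So each $\psi_r$ is a finite sum
of constant vectors times functions $e^{i\ip JT}$, in which $T$ is a combination of
at most $p$ tensors $(\hat x^b)^{\otimes q}$. Hence
$\psi_r\in\mathcal K\otimes\mathfrak F_p$.

Moreover, the part of $\psi_r$ of degree above $n_0$ is negligible. To see this, let
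$\Gamma=\sum_t|\gamma_t|\le N^{A+1}$. Taylor's theorem for $s\mapsto\psi_r(sJ)$
approximates $\psi_r(J)$ by a polynomial of degree below $n_0$, with error at most
$(\Gamma\sqrt N|J|)^{n_0}/n_0!$. Since
$\E|J|^{2n_0}\le(N^q+2n_0)^{n_0}\le(3n_0)^{n_0}$, this error has norm at most
$(3e^2\Gamma^2N/n_0)^{n_0/2}\le2^{-n_0}$.

\subsection{Hiding a Bit String}
Call $S\subset\{1,\dots,N\}$ \emph{large} if $|S|\ge\delta N$. For
$x\in\mathcal B^N$, let $x_S$ be $x$ with the coordinates outside $S$ set to zero,
and let $w_{x,S}=x_S/\sqrt{|S|}$. For a real unit vector $w$, the
\emph{$w$-degree} of a polynomial in $J$ is its degree in the component of $J$
orthogonal to $(w^\perp)^{\otimes q}$.

\begin{dfn}
The class $\mathcal D_x(d,b)$ consists of the sums
$\Delta=\sum_{S\text{ large}}\Delta_S$ in which each $\Delta_S$ is a
$\mathcal K$-valued polynomial with $w_{x,S}$-degree at most $d$ and
$\|\Delta_S\|\le b$.
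\end{dfn}

\begin{lem}\label{lem:hide}
If $c$ is small enough, then for each $r$ there are
$L_{r,x}\in\mathcal D_x(m,1)$, with all summands of total degree at most $n_0$, such
that
\[
\sum_{x\in\mathcal B^N}\|\psi_r-L_{r,x}\|^2=O(K).
\]
\end{lem}

\begin{proof}
\emph{Measuring the subspace.}
Let $dV$ be the Haar probability measure on $p$-dimensional subspaces of $\C^N$. For
$\lambda$ with at most $p$ rows, let $F_V$ act on
$\mathbb S_\lambda(\C^N)\otimes[\lambda]$ as
\begin{align}
F_V=\frac{d_N(\lambda)}{d_p(\lambda)}\,\mathbb S_\lambda(P_V)\otimes I .
\end{align}
The projection $\mathbb S_\lambda(P_V)$ has rank $d_p(\lambda)$, so Schur's lemma
gives $\int F_V\,dV=I$. Also, $F_V$ commutes with permutations of the $\ell$
factors. Thus $F(\mathcal A)=\int_{\mathcal A}F_V\,dV$ is a positive
operator-valued measure on $\mathfrak F_p$ that preserves the degree.

\emph{Directions nearly orthogonal to $V$ have low degree.}
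For a real unit vector $w$, let $\mathsf n_w=\sum_{j\le\ell}(ww^{\mathsf T})_j$
count the tensor factors along $w$. Take a real orthonormal basis of $\R^N$
containing $w$. The products of Hermite polynomials in the corresponding entries of
$J$ diagonalize $\mathsf n_w$. Each entry outside $(w^\perp)^{\otimes q}$ has at
least one index along $w$. So a polynomial in the range of
$\one\{\mathsf n_w\le m\}$ has $w$-degree at most $m$.

Put $\theta=1/(N\sqrt{qn_0})$ and $\mathcal A_w=\{V:|P_Vw|\le\theta\}$. We claim
that, on degrees at most $n_0$, every measurable $\mathcal A\subset\mathcal A_w$
satisfies
\begin{align}\label{eq:leak}
\big\|\one\{\mathsf n_w>m\}F(\mathcal A)\big\|_{\rm op}^2\le(1+qn_0)^pN^{-m}.
\end{align}
Under the unitary group of $w^\perp\subset\C^N$, the space $\mathbb S_\lambda(\C^N)$
splits without multiplicity into the spaces $\mathbb S_\mu(w^\perp)$ with $\mu$
interlacing $\lambda$. On such a summand, $\mathsf n_w$ equals the number $k$ of
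boxes of $\lambda/\mu$. The operator $F(\mathcal A_w)$ commutes with this group, so
it acts there as a scalar $f_{\lambda\mu}$. For $V\in\mathcal A_w$, summing over the
positions of the $k$ factors gives
\[
\big\|P_V^{\otimes\ell}\,\one\{\mathsf n_w=k\}\,P_V^{\otimes\ell}\big\|_{\rm op}
\le\binom\ell k\theta^{2k}.
\]
Taking the trace of $F(\mathcal A_w)$ over the summand, we obtain
$f_{\lambda\mu}\,d_{N-1}(\mu)\le d_N(\lambda)(\ell\theta^2)^k$. The hook-content
formula and Pieri's rule give, respectively,
\[
\frac{d_N(\lambda)}{d_{N-1}(\lambda)}=\prod_{i\le p}\frac{N-i+\lambda_i}{N-i}
\le(1+\ell)^p,\qquad d_{N-1}(\lambda)\le N^kd_{N-1}(\mu).
\]
Hence $f_{\lambda\mu}\le(1+\ell)^p(N\ell\theta^2)^k\le(1+qn_0)^pN^{-k}$. Since
$F(\mathcal A)^2\preceq F(\mathcal A)\preceq F(\mathcal A_w)$, Eq.~\eqref{eq:leak}
follows. Its right side is negligible, because $p\log N=O(N)$.

\emph{A subspace exposes few strings.}
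Say that $V$ \emph{exposes} $x$ if $|P_Vw_{x,S}|>\theta$ for every large $S$. Cover
the unit ball of $V$ by at most $(3/(\theta\sqrt\delta))^{2p}$ balls of radius
$\theta\sqrt\delta$. For small $c$ this number is at most $e^{\epsilon^2N/16}$.
Suppose that $P_V\hat x$ and $P_V\hat x'$ lie in the same ball, and that the set $S$
on which $x$ and $x'$ differ is large. Then
$\hat x-\hat x'=2\sqrt{|S|/N}\,w_{x,S}$ gives $|P_Vw_{x,S}|\le\theta$, so $x$ is not
exposed. The exposed strings belonging to one ball are therefore within Hamming
distance $\delta N$ of each other. By the choice of $\delta$, there are at most
$e^{\epsilon^2N/16}$ of them. So each $V$ exposes at most $K$ strings.

\emph{The decomposition.}
Let $\mathcal E_x$ be the set of $V$ that expose $x$. Partition its complement into
measurable sets $\mathcal A_{x,S}\subset\mathcal A_{w_{x,S}}$ indexed by large $S$.
Let $\varphi$ be the part of $\psi_r$ of degree at most $n_0$, and put
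\begin{align}
L_{r,x}=\sum_{S\text{ large}}\one\{\mathsf n_{w_{x,S}}\le m\}\,
F(\mathcal A_{x,S})\,\varphi\ \in\ \mathcal D_x(m,1).
\end{align}
By Eq.~\eqref{eq:leak} and Sec.~\ref{sec:rank}, the difference $\psi_r-L_{r,x}$
equals $F(\mathcal E_x)\varphi$ up to a negligible error. Finally,
\[
\sum_x\|F(\mathcal E_x)\varphi\|^2\le\sum_x\ip\varphi{F(\mathcal E_x)\varphi}
=\int\#\{x:V\text{ exposes }x\}\,\ip\varphi{F_V\varphi}\,dV\le K.\qedhere
\]
\end{proof}

\subsection{Energy of a Hidden String}
The summands of an element of $\mathcal D_x$ may cancel almost completely. The next
lemma nevertheless gives a bound in terms of the norm of their sum.

\begin{lem}\label{lem:energy}
For large $N$ there is an event $\mathcal G$ with $\Prob(J\notin\mathcal G)\le e^{-N}$
such that, for all $x\in\mathcal B^N$ and $\Delta\in\mathcal D_x(2m,3)$,
\begin{align}
\big\|\one_{\mathcal G}\one\{H(x)\ge\epsilon N\}\,\Delta\big\|^2
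\le2e^{-\epsilon^2N/4}\big(\|\Delta\|^2+4e^{-N}\big).
\end{align}
\end{lem}

\begin{proof}
Let $q_1=\lfloor q/2\rfloor$, $q_2=q-q_1$, $v=2e^{-\delta q_1}$ and
$R=e^{64/\epsilon^2}$. Eq.~\eqref{eq:q} gives $R\sqrt v\le1/10$.

\emph{A common direction of low degree.}
Write $T=\hat x^{\otimes q}$, so that $|T|=1$ and $H(x)=\sqrt N\ip JT$. For large $S$
and $S'$, define
\begin{align}
u=\big(\hat x^{\otimes q_1}-\hat x_{S^c}^{\otimes q_1}\big)\otimes
\big(\hat x^{\otimes q_2}-\hat x_{S'^c}^{\otimes q_2}\big),\qquad
\bar u=\frac u{|u|^2},\qquad\eta=\eta_{x,S,S'}=T-\bar u .
\end{align}
The projection of $\hat x$ onto $w_{x,S}^\perp$ is $\hat x_{S^c}$. The first factor
therefore makes $u$ orthogonal to $(w_{x,S}^\perp)^{\otimes q}$, and the second makes
it orthogonal to $(w_{x,S'}^\perp)^{\otimes q}$. So both $\Delta_S$ and
$\Delta_{S'}$ have degree at most $2m$ in the direction $u$. Also,
\[
\ip uT=|u|^2=\big(1-(1-|S|/N)^{q_1}\big)\big(1-(1-|S'|/N)^{q_2}\big)\ge1-v .
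\]
It follows that $\eta\perp T$, that $|\eta|^2=|u|^{-2}-1\le2v$, and that
$|\bar u|\le2$.

\emph{A smooth cutoff.}
Let $\mathcal G$ be the set of tensors $J$ with
$|\ip J{\eta_{x,S,S'}}|\le4\sqrt{vN}$ for all $x,S,S'$. Its complement has
probability at most $2\cdot8^Ne^{-4N}\le e^{-N}$. Now fix $x$. Let $\mathcal C$ be
the set of tensors with $|\ip J{\eta_{x,S,S'}}|\le8\sqrt{vN}$ for all $S,S'$. With
$J'$ an independent copy of $J$, put $\chi(J)=\Prob(J+J'\in\mathcal C\mid J)$. Then
$0\le\chi\le1$, and $\chi\ge\frac12$ on $\mathcal G$. Since every $\eta$ is
orthogonal to $T$, the function $\chi$ is invariant under translation along $T$.
Consider the entire function
\begin{align}\label{eq:f}
f(s)=e^{-s^2N/2}\,\E\big[\chi(J)\,e^{sH(x)}\,|\Delta(J)|^2\big].
\end{align}

\emph{Growth on a large disc.}
Write $f=\sum_{S,S'}f_{SS'}$, where $f_{SS'}$ has the polynomial
$\pi(J)=\ip{\Delta_S(J)}{\Delta_{S'}(J)}_{\mathcal K}$ in place of $|\Delta(J)|^2$.
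Let $t=s\sqrt N$ be real. We apply the Gaussian shift formula three times, shifting
$J$ along $T$, then $J$ along $\eta$, then $J'$ along $\eta$:
\begin{align}
f_{SS'}(s)&=\E\big[\chi(J)\,\pi(J+t\eta+t\bar u)\big]\notag\\
&=e^{-t^2|\eta|^2/2}\,\E\big[\chi(J-t\eta)\,e^{t\ip J\eta}\,\pi(J+t\bar u)\big]\notag\\
&=e^{-t^2|\eta|^2}\,\E\big[\one_{\mathcal C}(J+J')\,e^{t\ip{J-J'}\eta}\,
\pi(J+t\bar u)\big].
\end{align}
The last expression is entire in $t$, so it equals $f_{SS'}(s)$ for all complex $s$.
Write $J-J'=(J+J')-2J'$. Bound the first term using $\mathcal C$, then drop the
indicator and integrate over $J'$. This gives
\begin{align}
|f_{SS'}(s)|\le\exp\big(N(8\sqrt v\,|s|+6v|s|^2)\big)\,\E|\pi(J+t\bar u)| .
\end{align}
If a polynomial $\varphi$ has degree at most $2m$ along $\bar u$, its Hermite
expansion shows that $\|\partial_{\bar u}\varphi\|\le|\bar u|\sqrt{2m}\,\|\varphi\|$.
Taylor's formula then gives
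$\|\varphi(\cdot+t\bar u)\|\le e^{2|t|\sqrt{2m}}\|\varphi\|$ for complex $t$. By
Cauchy--Schwarz, $\E|\pi(J+t\bar u)|\le9e^{4R\sqrt{2mN}}=e^{o(N)}$ for $|s|\le R$.
There are at most $4^N$ pairs $(S,S')$, and $8\sqrt vR+6vR^2\le1$. Hence, for large
$N$,
\begin{align}\label{eq:disc}
|f(s)|\le e^{3N}\qquad(|s|\le R).
\end{align}

\emph{Extrapolation from the imaginary axis.}
Let $k=\lceil\epsilon^2N/16\rceil$, and let $f_0$ be the Taylor polynomial of $f$ of
degree $k-1$. Cauchy's estimate and Eq.~\eqref{eq:disc} give
$|f-f_0|\le2e^{3N}R^{-k}\le2e^{-N}$ on the unit disc. On the segment from
$-i\epsilon/2$ to $i\epsilon/2$, Eq.~\eqref{eq:f} gives
$|f|\le e^{\epsilon^2N/8}\|\Delta\|^2$.

Bernstein's inequality states that a polynomial of degree $d$ bounded by $1$ on
$[-1,1]$ is bounded by $\varrho^d$ on the ellipse with foci $\pm1$ and semi-axis sum
$\varrho$. At $\pm2i$ we have $\varrho=2+\sqrt5<e^2$. Applying this to
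$s\mapsto f_0(i\epsilon s/2)$ yields
\[
f(\epsilon)\le e^{\epsilon^2N/8}\big(e^{\epsilon^2N/8}\|\Delta\|^2+2e^{-N}\big)+2e^{-N}
\le e^{\epsilon^2N/4}\big(\|\Delta\|^2+4e^{-N}\big).
\]
On the other hand, Eq.~\eqref{eq:f} shows that
$f(\epsilon)\ge\frac12e^{\epsilon^2N/2}
\|\one_{\mathcal G}\one\{H(x)\ge\epsilon N\}\Delta\|^2$. The lemma follows.
\end{proof}

\subsection{Summing over the Circuit}
\begin{proof}[Proof of Theorem~\ref{thm:qaoa}]
For $r\ge1$ take $L_{r,x}$ from Lemma~\ref{lem:hide}. Take $L_{0,x}=\psi_0$, which is
constant in $J$ and so lies in $\mathcal D_x(m,1)$. Define
\begin{align}
\Delta_{r,x}=Q_rL_{r-1,x}-L_{r,x}\quad(1\le r\le M),\qquad
\Delta_{M+1,x}=\Pi_xL_{M,x}.
\end{align}
For $r\le M$ we have $\Delta_{r,x}=(\psi_r-L_{r,x})-Q_r(\psi_{r-1}-L_{r-1,x})$. Also
$\sum_x\|\Pi_x\psi_M\|^2=1$. Lemma~\ref{lem:hide} therefore gives
\begin{align}\label{eq:sum}
\sum_x\|\Delta_{r,x}\|^2=O(K)\qquad(1\le r\le M+1).
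\end{align}

Each $\Delta_{r,x}$ is within a negligible distance of $\mathcal D_x(2m,3)$. This is
immediate for $r=M+1$. For $r\le M$, replace $e^{-i\tau_r\hat C}$ by its Taylor
polynomial of degree $m-1$, which raises every $w$-degree by less than $m$. On
polynomials of degree $d$, the operator $\hat C$ has norm at most $2\sqrt{N(d+1)}$.
The error in each of the at most $2^N$ summands is thus at most
$\big(2|\tau_r|\sqrt{N(n_0+m)}\big)^m\le N^{-m}$.

By telescoping,
\begin{align}
\psi_M=L_{M,x}+\sum_{r=1}^MQ_M\cdots Q_{r+1}\Delta_{r,x}.
\end{align}
Let $I_x=\one_{\mathcal G}\one\{H(x)\ge\epsilon N\}$. This is a scalar function of
$J$, and every $Q_r$ is unitary for each value of $J$. Hence
$\|I_x\Pi_x\psi_M\|\le\sum_{r=1}^{M+1}\|I_x\Delta_{r,x}\|$. Cauchy--Schwarz,
Lemma~\ref{lem:energy} and Eq.~\eqref{eq:sum} now give
\begin{align}
\Prob\big(H(z)\ge\epsilon N\big)
&\le e^{-N}+\sum_x\|I_x\Pi_x\psi_M\|^2\notag\\
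&\le e^{-N}+(M+1)^2e^{-\epsilon^2N/4}\,O\big(K+2^Ne^{-N}\big).
\end{align}
Since $M=N^{O(1)}$ and $K=e^{\epsilon^2N/8}$, this is at most
$e^{-\epsilon^2N/10}$ for large $N$.
\end{proof}

\subsection{Angles Optimized for the Instance}
\begin{proof}[Proof of Corollary~\ref{cor:qaoa}]
Padding with zero angles, we may take $p=\lfloor cN/\log N\rfloor$. With probability
at least $1-e^{-N}$ we have $\max_{\mathcal B^N}|H|\le2N$, and we work on this event.
Let $\phi(\bs\gamma,\bs\beta)=\one\{\hat C\ge\epsilon N\}\ket{\bs\gamma,\bs\beta}$.
Its $N$th derivative in any one angle has norm at most $(2N)^N$.

Cut the range of each angle into intervals of length at most $N^{-2}$, and place $N$
Chebyshev nodes in each interval. Polynomial interpolation in one angle has operator
norm at most $N$ in the supremum norm, and its error on $\phi$ is at most $(2/N)^N$.
Interpolating in the $2p$ angles in turn gives
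\begin{align}
\sup|\phi|\le N^{2p}\Big(\max_{\text{nodes}}|\phi|+2p\,(2/N)^N\Big).
\end{align}
The product grid has $N^{O(p)}=e^{O(cN)}$ nodes. At each node,
Theorem~\ref{thm:qaoa} gives $\E|\phi|^2\le e^{-\epsilon^2N/10}$. By Markov's
inequality, $\max_{\text{nodes}}|\phi|^2\le e^{O(cN)-3\epsilon^2N/40}$ with
probability at least $1-e^{-\epsilon^2N/40}$. For small $c$ we conclude that
$\sup|\phi|^2\le e^{-\epsilon^2N/20}$. The expected energy is then at most
$\epsilon N+2Ne^{-\epsilon^2N/20}\le\epsilon N+1$.
\end{proof}

\section{Discussion and Conclusion}
We have replaced the conditional, fixed-depth obstruction of Ref.~\cite{GM} by an
unconditional one at the level $\ALG$, valid up to linear depth. In particular, a
non-adiabatic schedule cannot take the MF-AOA past $\ALG$ in this range. For large
$q$, the QAOA also stays far from the optimum up to depth of order $N/\log N$. Its
ground-state probability in this range is exponentially small, at a rate bounded below
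independently of $p$, even with optimized angles. For such $q$, a separation that
relies on the QAOA approaching the optimum requires at least nearly linear depth.

The quantum result is less precise than the classical one. We have not optimized the
constants in Eq.~\eqref{eq:q}, which asks for $q$ of order $10^4$ already at
$\epsilon=1$. The case $q=4$ is therefore not covered. The result also leaves open
whether the QAOA can exceed $\ALG$ by a small amount at sublinear depth. Both proofs
use Gaussian couplings and do not apply to the sparse Max-$4$-XORSAT instances
simulated in Ref.~\cite{GM}. Finally, we have not shown that any schedule of the
MF-AOA attains $\ALG$.

\appendix
\section{The Gap Between $\ALG$ and $\OPT$}\label{app:gap}
Let $q\ge3$. Let $\zeta_*$ be a nondecreasing function with
$\mathsf P(\zeta_*)=\OPT$, and let $\Phi_*$ be the corresponding solution of
Eq.~\eqref{eq:pde}. By evenness and the first fact of Sec.~\ref{sec:alg}, there is
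$\Lambda>0$ such that $\Phi_*(t,x)\le\Phi_*(t,0)+\Lambda x^2/2$ for $t\le\frac12$.
Convexity and Eq.~\eqref{eq:pde} give $\Phi_*(t,0)\le\Phi_*(0,0)$.

For $0<t\le\frac12$, let $\zeta\in\mathcal L$ equal the constant
$\kappa=1/(2\Lambda\xi'(t))$ on $[0,t)$ and equal $\zeta_*$ on $[t,1)$. With $g$ a
standard Gaussian, the Cole--Hopf formula gives
\[
\Phi_\zeta(0,0)=\frac1\kappa\log\E\,e^{\kappa\Phi_*(t,\sqrt{\xi'(t)}\,g)}
\le\Phi_*(0,0)+\frac1\kappa\log\E\,e^{g^2/4}
=\Phi_*(0,0)+\Lambda\xi'(t)\log2 .
\]
Since $\int_0^ts\,\xi''(s)\,ds=(q-1)t^q$, it follows that
\[
\mathsf P(\zeta)\le\OPT-\frac{(q-1)\,t}{4q\Lambda}+\Lambda q\,t^{q-1}\log2
+\frac{q-1}2\,\zeta_*(\tfrac12)\,t^q .
\]
As $q\ge3$, the negative term dominates for small $t$. Hence $\ALG<\OPT$.

\end{document}
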